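\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\T}{\mathbb T^d}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Euler flows satisfying the entropy rate criterion]{Existence and non-uniqueness of incompressible Euler flows satisfying Dafermos' entropy rate criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove that Dafermos' entropy rate criterion never restores uniqueness for the incompressible Euler equations on the torus, in any dimension $d\ge2$. Every initial datum of finite energy has a global weak solution, with nonincreasing energy, that satisfies the criterion at all times except possibly one. If the datum has several solutions with nonincreasing energy, then either none or infinitely many of them satisfy the criterion at all times. The second case occurs for a dense set of data. The solutions we construct have an absolutely continuous, strictly decreasing energy. The optimality of their dissipation rate comes from Brenier's dual formulation of the Cauchy problem.

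\subsubsection*{Keywords}
Euler equations, entropy rate criterion, maximal dissipation, convex duality, convex integration.

\section*{Introduction}
When an evolution equation has many weak solutions, one may try to keep only those whose total entropy falls fastest. For the Burgers equation with an increasing jump as initial datum, this rule prefers the rarefaction wave to the travelling jump. Dafermos \cite{Da} proposed it in 1973 as a general principle, the entropy rate criterion. We study it for the Euler equations
\begin{equation}\label{euler}
\partial_tu+\PP\dv(u\otimes u)=0,\qquad \dv u=0,
\end{equation}
on $\T=(\R/\mathbb Z)^d$, $d\ge2$, where $\PP$ is the Leray projector. The entropy is the kinetic energy $E[a]=\frac12\|a\|^2$, defined on the space $\HH$ of divergence-free $L^2$ fields. Unmarked norms and brackets are those of $L^2(\T)$.

A \emph{weak solution} from $a\in\HH$ on $[0,T]$ is a weakly continuous map $u:[0,T]\to\HH$ with $u(0)=a$ and
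\begin{equation}\label{weak}
\int_0^T\!\!\int_{\T}\big(u\cdot\partial_tW+u\otimes u:\nabla W\big)+\langle a,W(0)\rangle=0
\end{equation}
for all smooth divergence-free $W$ with $W(T)=0$. The definition extends to other time intervals in the usual way. The solution is \emph{admissible} if $E[u(t)]$ is nonincreasing. The optimal rate of a state $a\in\HH$ is
\begin{equation}\label{rate}
r^*(a)=\inf_v\ \limsup_{t\downarrow0}\frac{E[v(t)]-E[a]}{t},
\end{equation}
where $v$ ranges over all weak solutions from $a$, admissible or not, on intervals of any length. We say that $u$ \emph{satisfies the criterion at time} $\tau$ if $E[u(\cdot)]$ has a right derivative at $\tau$, possibly $-\infty$, and
\begin{equation}\label{criterion}
\frac{d_+}{dt}E[u(\tau)]=r^*(u(\tau)).
\end{equation}
In particular, no solution that agrees with $u$ up to time $\tau$ has an energy with a smaller right derivative there, which is Dafermos' requirement.

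Admissible solutions are not unique in general \cite{DS1,SW,CZZ}. De Lellis and Sz\'ekelyhidi \cite{DS2} discussed whether maximal dissipation could single one out, and left the question open. Rates have been optimized within particular families of solutions issued from vortex sheets \cite{Sz,MS}. For compressible fluids, Feireisl \cite{Fe} showed that the solutions given by convex integration violate a version of the principle, and suggested it as a uniqueness criterion. Other works show that the principle can reject the classical solution of a Riemann problem (\cite{CK,Ma}, see also \cite{CFKM}). These results exclude solutions and do not produce any that pass the test. On the positive side, Vorotnikov \cite{Vo} proved the principle for strong solutions of several fluid models. The non-unique planar flows of \cite{Ch,HQSZ} can be expected to pass the test with rate zero, but they conserve energy and start from specially designed data. For general data, weak solutions with $E[u(t)]\le E[u(0)]$ have just been obtained by Demmel and Wiedemann \cite{DW}. To our knowledge, no dissipative solution of (\ref{euler}) was known to satisfy the criterion at all times.

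Checking (\ref{criterion}) requires a lower bound for the energy of \emph{all} weak solutions from a rough state. We obtain it from the idea of Brenier \cite{Br1,Br2}: minimize a time integral of the entropy, and treat the test fields in (\ref{weak}) as Lagrange multipliers. For a weight $h(t)\ge0$, every weak solution $v$ from $a$ satisfies
\begin{equation}\label{supinf}
\int_0^T\!hE[v]\,dt\ \ge\ \sup_W\inf_{z}\int_0^T\!\!\int_{\T}\Big(h\frac{|z|^2}2-z\cdot\partial_tW-z\otimes z:\nabla W\Big)-\langle a,W(0)\rangle .
\end{equation}
Brenier starts from a smooth solution and finds a multiplier that proves it optimal. We go the other way and build a rough solution to fit a sequence of multipliers. The spare energy of each approximate solution is stored in a thin vortex whose decay almost saturates (\ref{supinf}). All other errors are confined to short time intervals, on which the dissipation is increased.

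Section \ref{s1} derives from (\ref{supinf}) a bound for $r^*$. Section \ref{s2} states the two main results: an approximation theorem, proved in Section \ref{s3}, and its consequence for the Cauchy problem, proved in Section \ref{s4}. Two facts on relaxed solutions, which follow the methods of \cite{DW}, are proved in Appendix 1.

\section{A dual bound for the rate of dissipation}\label{s1}

We write $S(U)=\frac12(\nabla U+\nabla U^T)$.

\begin{Theorem}\label{dual}
Let $a\in\HH$. Let $U_n$ be smooth divergence-free fields on $\T$ and let $L_n\to\infty$ be such that
$$
S(U_n)\ge-L_n\Id,\qquad \|\PP\dv(U_n\otimes U_n)\|^2=o(L_n).
$$
Then $r^*(a)\ge-\liminf_n L_n\|a-U_n\|^2$.
\end{Theorem}

Thus only the part of the state that is not captured by $U_n$ can sustain dissipation. The constant $1$ in front of the lower limit is essential below. The exponential weight in the proof was added to Brenier's scheme by Vorotnikov (see \cite{Vo}), and the computation is related to Lions' inequality for dissipative solutions \cite{Li}.

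\subsubsection*{Proof of Theorem \ref{dual}}
Suppose that $r^*(a)<-D<0$. Then some weak solution $v$ from $a$ satisfies $E[v(t)]\le E[a]-Dt$ on an interval $[0,T]$. Fix $\delta>0$, drop the index $n$, and set
$$
\Lambda=2(1+\delta)L,\qquad H(t)=e^{-\Lambda t}-e^{-\Lambda T},\qquad h=-H'\ge\Lambda H .
$$
Let $z=v-U$ and $f=\PP\dv(U\otimes U)$. Since $z$ and $U$ are divergence-free,
$$
\int_{\T}v\otimes v:\nabla U=\int_{\T}z\otimes z:S(U)+\langle z,f\rangle .
$$
Using (\ref{weak}) with $W=-H(t)U(x)$ and completing the squares, we get
\begin{align*}
\int_0^T&h\,(E[v]-E[a])\,dt+\frac{H(0)}2\|a-U\|^2\\
&=\int_0^T\Big(\frac h2\|z\|^2+H\int_{\T}z\otimes z:S(U)+H\langle z,f\rangle\Big)dt\\
&\ge\int_0^TH\big(\delta L\|z\|^2-\|z\|\,\|f\|\big)dt\ \ge\ -\frac{\|f\|^2}{4\delta L}\int_0^TH\,dt .
\end{align*}
The first integral is at most $-D\int_0^Tth\,dt=-D\int_0^TH\,dt$. As $H(0)\le1$, it follows that
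$$
D\le\frac{\|a-U\|^2}{2\int_0^TH\,dt}+\frac{\|f\|^2}{4\delta L}.
$$
When $n\to\infty$ we have $\Lambda\int_0^TH\,dt\to1$. Hence $D\le(1+\delta)\liminf L_n\|a-U_n\|^2$, and $\delta$ is arbitrary.
\subsubsection*{End of proof}

\section{Solutions that dissipate at the maximal rate}\label{s2}

We first recall the convex relaxation of (\ref{euler}). A \emph{relaxed solution} from $a$ is a pair $(v,M)$ with the following properties. The map $v:[0,\infty)\to\HH$ is weakly continuous, with $v(0)=a$. The $M_t$ form a bounded, weakly measurable family of symmetric matrix-valued measures, with $M_t\ge v(t)\otimes v(t)\,dx$ for almost every $t$. Finally, (\ref{weak}) holds for every $T$ with $v,M$ in place of $u,u\otimes u$. The \emph{energy} of $(v,M)$ is $\frac12\tr M_t(\T)$, and bounds on it are meant for almost every $t$.

The Galerkin method gives, from every $a$, a relaxed solution with energy at most $E[a]$ \cite[Lemma 1]{DW}. So any weak or relaxed solution can be \emph{restarted} at a time $s$, that is, continued with energy at most $E[v(s)]$. Countable convex combinations of relaxed solutions from $a$ with uniformly bounded energies are relaxed solutions.

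We call $a$ a \emph{branching state} if some relaxed solution from $a$ has energy at most $E[a]-g(t)$, where $g:(0,\infty)\to(0,\infty)$ is nondecreasing. Such a function $g$ is called a \emph{deficit} of $a$.

\begin{Proposition}\label{branch}
(i) If a weak solution from $a$ has upper limit $-\kappa\in[-\infty,0)$ in (\ref{rate}), then $a$ has a deficit with $\liminf_{t\downarrow0}g(t)/t\ge\kappa$.

(ii) For each $u_0\in\HH$ there are $\tau^*\in[0,\infty]$ and an admissible solution $u^*$ from $u_0$ on $[0,\tau^*]\cap\R$, with which every admissible solution from $u_0$ agrees there. For $\tau<\tau^*$, the state $u^*(\tau)$ is not branching and the criterion holds at $\tau$. If $\tau^*<\infty$, then $u^*(\tau^*)$ is branching.
\end{Proposition}

The proof is in Appendix 1. Our first main result says that the criterion, imposed at all positive times, leaves the large-scale motion and the energy profile essentially free.

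\begin{Theorem}\label{approx}
Let $(v,M)$ be a relaxed solution from $a\in\HH$. Let $e$ be a bounded smooth function on $(0,\infty)$ with $e'<0$ and
\begin{equation}\label{margin}
\operatorname*{ess\,inf}_{t\ge s}\Big(e(t)-\frac12\tr M_t(\T)\Big)>0\qquad\text{for every }s>0 .
\end{equation}
For each $\varepsilon>0$ there is a global weak solution $u$ from $a$, strongly continuous on $(0,\infty)$, with the following properties.

(i) $\sup_t\|u(t)-v(t)\|_{H^{-1}}\le\varepsilon$.

(ii) There is $G:(0,\infty)\to[0,\infty]$ with $\int_0^tG\le\varepsilon\min(1,t^2)$ such that, for every $t>0$,
$$
E[u(t)]=e(t)-\int_0^tG,\qquad \frac d{dt}E[u(t)]=e'(t)-G(t).
$$

(iii) $u$ satisfies the criterion at every time $\tau>0$.
\end{Theorem}

\begin{Theorem}\label{main}
Let $d\ge2$ and $u_0\in\HH$, and let $\tau^*$, $u^*$ be as in Proposition \ref{branch}.

(i) If $\tau^*=\infty$, there is exactly one global admissible solution from $u_0$. It satisfies the criterion at all times.

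(ii) If $\tau^*<\infty$, infinitely many global admissible solutions from $u_0$ satisfy the criterion at every $\tau\ne\tau^*$ and have an absolutely continuous, strictly decreasing energy on $[\tau^*,\infty)$.

(iii) If, in addition, the infimum defining $r^*(u^*(\tau^*))$ is attained, infinitely many of these solutions satisfy the criterion at all times. The infimum is attained whenever it equals $0$ or $-\infty$.

(iv) The data for which $\tau^*=0$ and this infimum is attained are dense in $\HH$.
\end{Theorem}

If the infimum in (iii) is not attained, no admissible solution satisfies the criterion at $\tau^*$. Therefore \emph{there is no initial datum for which the criterion selects exactly one among several admissible solutions.}

\subsubsection*{Remark}
The function $G$ is integrable, but it may be infinite on a null set of times. We do not know whether this can be avoided, nor whether the infimum in (iii) is always attained. We do not claim that our solutions are bounded or satisfy the local energy inequality. The variant of the principle used in \cite{Fe} compares the energies themselves on a right neighbourhood of $\tau$. It is more restrictive than Dafermos' comparison of rates and is not treated here.

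\subsubsection*{Remark: an analogy with a flywheel}
The thin vortex acts as a flywheel, and the fluctuations at still smaller scales act as its brake. Theorem \ref{dual} bounds the power that a brake of given size can absorb. We fit the smallest brake that gives the prescribed dissipation, so that no other continuation can sustain a higher rate.

\section{Proof of Theorem \ref{approx}}\label{s3}

We begin with smooth subsolutions and two ways of perturbing them. We then construct a vortex adapted to Theorem \ref{dual}. These tools give one step of an iteration, whose limit is the required solution.

\subsection{Subsolutions and elementary perturbations}
For a symmetric $d\times d$ matrix $R$, let
$$
N(R)=\tfrac12\big(\tr R-d\,\lambda_{\min}(R)\big).
$$
This function is subadditive and positively homogeneous. It depends only on the traceless part of $R$ and is comparable to the norm of that part. Also $N(R)\le\frac12\tr R$ when $R\ge0$.

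A \emph{subsolution} is a smooth pair $(v,R)$ on $(0,\infty)\times\T$, with $R$ symmetric, such that
$$
\partial_tv+\PP\dv(v\otimes v+R)=0,\qquad\dv v=0 .
$$
Its generalized energy, as in \cite{DS1}, is $\EE(t)=E[v(t)]+\int_{\T}N(R(t))$. We may always replace $R$ by its traceless part. We call $(v,R,e)$ a \emph{strict triple} if $e$ is smooth and bounded, $e'<0$, and $\inf_{t\ge s}(e-\EE)>0$ for every $s>0$.

\begin{Proposition}\label{smooth}
Under the assumptions of Theorem \ref{approx}, there is a strict triple $(v_0,R_0,e)$ with $\sup_t\|v_0-v\|_{H^{-1}}\le\varepsilon/2$ and $v_0(t)\to a$ in $H^{-1}$ as $t\downarrow0$.
\end{Proposition}

This is proved in Appendix 1. For a divergence-free field $F$ of zero mean we set $\mathcal RF=2S(\Delta^{-1}F)$, so that $\dv\mathcal RF=F$ and $\|\mathcal RF\|\le C\|F\|_{H^{-1}}$. The next statement is a form of the perturbation property of \cite{DS1}.

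\begin{Proposition}\label{waves}
Let $(v,R)$ be a subsolution and $J\subset(0,\infty)$ a compact interval. Let $Q\ge0$ be a continuous symmetric matrix field supported in the interior of $J\times\T$. For each $\eta>0$ there is a subsolution $(\tilde v,\tilde R)$, equal to $(v,R)$ for $t\notin J$, such that at all times
$$
\|\tilde v-v\|_{H^{-1}}+\|\tilde R-R+Q\|+\Big|E[\tilde v]-E[v]-\frac12\int_{\T}\tr Q\Big|\le\eta .
$$
\end{Proposition}

\subsubsection*{Proof of Proposition \ref{waves}}
By a partition of unity, $Q$ is a uniform limit of finite sums of terms $b^2\xi\otimes\xi$, where $\xi$ is a constant unit vector and $b$ is continuous and supported in the interior of $J\times\T$. These terms can be treated one after another. So we assume $Q=b^2\xi\otimes\xi$ and fix a unit vector $k\perp\xi$.

Let $1/h$ be a large integer. Cut $\T$ into cubes of side $h$. For each cube, cut the time axis into intervals of length $h$, in such a way that different cubes share no cut point. On each resulting cell $c$, let $v_c,b_c$ be the values of $v,b$ at the centre. Let $\chi_c\in C_c^\infty(c;[0,1])$ be the product of a space cutoff and a time cutoff. The space cutoff equals $1$ on a fraction $1-h$ of the cube. The time cutoff differs from $1$ only so close to the cut points that, at any time, at most one cube is affected.

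Take a smooth $1$-periodic $\Psi$ with $|\Psi'|\le1$, and with $|\Psi'|=1$ on a fraction $1-h$ of the period. Set $w=\sum_cw_c$, where
$$
w_c=b_c\,(\xi\otimes k-k\otimes\xi)\nabla\Big(\chi_c\,\lambda^{-1}\Psi\big(\lambda k\cdot(x-v_ct)\big)\Big).
$$
For small $h$, only cells inside $J\times\T$ contribute. Both $w$ and $F=\sum_c(\partial_t+v_c\cdot\nabla)w_c$ are divergences of antisymmetric fields of size $O(1/\lambda)$. They are therefore divergence-free, of zero mean, and $O(1/\lambda)$ in $H^{-1}$. We obtain a subsolution by setting $\tilde v=v+w$ and
$$
\tilde R=R-w\otimes w-\sum_c\big((v-v_c)\otimes w_c+w_c\otimes(v-v_c)\big)-\mathcal RF .
$$
We have $w_c=b_c\chi_c\Psi'\xi+O(1/\lambda)$. For large $\lambda$ and at every time, $\sum_c\chi_c^2\Psi'^2=1$ outside a set of measure $O(h)$. Hence $w\otimes w-Q$ and $\tilde R-R+Q$ tend to $0$ in $L^2$, uniformly in time, when $\lambda\to\infty$ and then $h\to0$. The energy estimate follows because $\langle v,w\rangle=O(1/\lambda)$.

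\medskip
Write $y=(x_1,x_2)$ and $\Gamma=\{x\in\T:y=0\}$. The vortex will be placed along $\Gamma$, where we first bring the fluid to rest.

\begin{Proposition}\label{axis}
Let $(v,R)$ be a subsolution, and let $I,J\subset(0,\infty)$ be compact intervals with $I$ in the interior of $J$. For each $\eta>0$ there is a subsolution $(\tilde v,\tilde R)$, equal to $(v,R)$ for $t\notin J$, such that $\tilde v=0$ near $I\times\Gamma$ and $\|\tilde v-v\|+\|\tilde R-R\|\le\eta$ at all times.
\end{Proposition}

\subsubsection*{Proof of Proposition \ref{axis}}
Near $\Gamma$, define an antisymmetric matrix $A$ by $A_{ij}=0$ for $i,j\ge2$ and, for $i\ge2$,
$$
A_{i1}=-A_{1i}=\int_0^{x_1}v_i(t,s,x_2,\dots)\,ds-\delta_{i2}\int_0^{x_2}v_1(t,0,s,x_3,\dots)\,ds .
$$
Since $\dv v=0$, we have $\sum_j\partial_jA_{ij}=v_i$ for every $i$. Moreover $A$ and $\partial_tA$ are $O(|y|)$. Let $w=-\chi(t)\dv(\zeta(y/h)A)$, where the cutoff $\chi$ is supported in $J$ and equals $1$ near $I$, and the cutoff $\zeta$ equals $1$ near the origin. Then $w$ is divergence-free with zero mean. Both $w$ and $\partial_tw$ are bounded independently of $h$ and are supported where $|y|\le Ch$. For small $h$ we can take $\tilde v=v+w$ and $\tilde R=R-\mathcal R\partial_tw-v\otimes w-w\otimes v-w\otimes w$.

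\subsection{A vortex that almost saturates the dual bound}
Suppose that a compactly supported divergence-free field $V$ equals $\dv\Sigma$ up to a gradient, with $\Sigma\ge0$, and that $S(V)\ge-L\,\Id$. Then $\int|V|^2=-\int S(V):\Sigma\le L\int\tr\Sigma$. We need a steady flow for which this is almost an equality.

\begin{Proposition}\label{vortex}
For each $\delta>0$ there are $L>0$, a divergence-free $V\in C_c^\infty(\R^2;\R^2)$ and a smooth compactly supported symmetric matrix field $\Sigma\ge0$, such that $\dv(V\otimes V)$ and $V-\dv\Sigma$ are gradients of functions in $C_c^\infty(\R^2)$, and
$$
\frac12\int|V|^2=1,\qquad S(V)\ge-L\,\Id,\qquad \frac12\int\tr\Sigma\le\frac{1+\delta}L .
$$
\end{Proposition}

\subsubsection*{Proof of Proposition \ref{vortex}}
Let $s=|y|$, $\nu=y/s$ and $B=\nu\otimes\nu^\perp+\nu^\perp\otimes\nu$. For $p,q\in C_c^\infty(0,\infty)$ with $q\ge|p|$, set
$$
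\Sigma=p(s)B+q(s)\Id,\qquad V=\omega(s)\nu^\perp,\qquad\omega=p'+2p/s .
$$
Then $\Sigma\ge0$ and $\dv\Sigma=V+\nabla q$. The field $\dv(V\otimes V)=-\omega^2\nu/s$ is the gradient of a compactly supported radial function. Also $S(V)=\frac12(\omega'-\omega/s)B$, so we take $L=\frac12\sup|\omega'-\omega/s|$.

The ratio $L\int\tr\Sigma\big/\int|V|^2$ is unchanged when $p,q$ are multiplied by a positive constant. So it suffices to make this ratio at most $1+\delta$. Take $p(s)=\Phi(s-n)$ with $\Phi\in C_c^\infty(\R)$, and take $q$ close to $|p|$ in $L^1$. For large $n$ the ratio is as close as we wish to
\begin{equation}\label{ratio}
\sup|\Phi''|\ \int|\Phi|\ \Big/\int\Phi'^2 .
\end{equation}
Let $\Phi_0$ be the odd $2$-periodic function equal to $s(1-s)/2$ on $[0,1]$. It is $C^{1,1}$, with $|\Phi_0''|=1$ almost everywhere, and $|\Phi_0|$ and $\Phi_0'^2$ both have mean $1/12$. Let $\chi$ be a cutoff with $0\le\chi\le1=\max\chi$. For $\Phi=\chi(s/K)\Phi_0(s)$, the quantity (\ref{ratio}) tends to $\int\chi/\int\chi^2$ as $K\to\infty$. This limit can be made arbitrarily close to $1$. Mollifying $\Phi$ finishes the proof.

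\medskip
For small $\ell$, we regard $V_\ell=\ell^{-1}V(y/\ell)$ and $\Sigma_\ell=\Sigma(y/\ell)$ as fields on $\T$, with zero remaining components. They are supported within distance $O(\ell)$ of $\Gamma$, and
\begin{equation}\label{scaled}
\begin{gathered}
\PP\dv(V_\ell\otimes V_\ell)=0,\qquad\PP\dv\Sigma_\ell=V_\ell,\qquad E[V_\ell]=1,\\
S(V_\ell)\ge-L\ell^{-2}\Id,\qquad\int_{\T}N(\Sigma_\ell)\le(1+\delta)\ell^2/L,\\
\|\Sigma_\ell\|_{L^1}=O(\ell^2),\quad\|V_\ell\|_{L^1}+\|V_\ell\|_{H^{-1}}=O(\ell),\quad\|\nabla V_\ell\|=O(1/\ell).
\end{gathered}
\end{equation}

\subsection{One step of the iteration}

\begin{Proposition}\label{step}
There is an absolute constant $C_0$ with the following property. Let $(v,R,e)$ be a strict triple, $I=[t_0,t_1]\subset(0,\infty)$, $J=[t_0/2,2t_1]$ and $\varepsilon>0$. There is a strict triple $(\tilde v,\tilde R,\tilde e)$, with $\tilde v=v$ for $t\notin J$ and $\tilde e(t)=e(t)-\int_0^tG$, such that:

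(a) $G\ge0$ is smooth and supported in $J$, and $\int G\le\varepsilon$. For $\tau\in I$, the mean of $G$ on any interval containing $\tau$ is at most $C_0G(\tau)$.

(b) $\sup_t\|\tilde v-v\|_{H^{-1}}\le\varepsilon$, and $\tilde e-E[\tilde v]\le\varepsilon$ on $I$.

(c) There is a bounded function $\tilde L\ge1/\varepsilon$ on $I$ such that, at each time in $I$ where $G<1$,
$$
S(\tilde v)\ge-\tilde L\,\Id,\quad\|\PP\dv(\tilde v\otimes\tilde v)\|^2\le\varepsilon\tilde L,\quad2\tilde L\,(\tilde e-E[\tilde v])\le(1+\varepsilon)|\tilde e'| .
$$
\end{Proposition}

\subsubsection*{Proof of Proposition \ref{step}}
Choose compact intervals $I\subset I_1\subset I_2\subset J$, each in the interior of the next. Let $\chi_1,\chi_2,\chi_3$ be time cutoffs with values in $[0,1]$. They equal $1$ on $I,I_1,I_2$ and are supported in the interiors of $I_1,I_2,J$, respectively. Fix $\sigma>0$ with
$$
4\sigma\le\varepsilon,\qquad4\sigma\le\inf_{t\ge t_0/2}(e-\EE).
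$$
Take the vortex of Proposition \ref{vortex} with $\delta=\varepsilon/3$. We choose in turn three small parameters $\theta,\eta,\ell$, and we set $\mu=\ell^{3/2}$. The symbols $O$ and $o$ refer to $\ell\to0$ with everything else fixed. They are uniform in time.

\smallskip
\emph{1. The new energy profile.} Let
$$
g_\theta(s)=2\big(1+\theta^{-2}\sin^2\pi s\big)^{-1/4},\qquad G(t)=\chi_1(t)g_\theta(t/\mu),
$$
and write $|s|_{\mathbb Z}=\dist(s,\mathbb Z)$. Then $g_\theta(s)\ge1$ when $|s|_{\mathbb Z}\le\theta$. Up to absolute constants, $g_\theta$ is comparable to $\min\big(1,(\theta/|s|_{\mathbb Z})^{1/2}\big)$.

The mean of $|\cdot|_{\mathbb Z}^{-1/2}$ on an interval $K\ni s$ is at most $C|s|_{\mathbb Z}^{-1/2}$. This is clear if $|K|\le|s|_{\mathbb Z}/2$, and otherwise it follows from the bound $C\max(1,|K|^{-1/2})$ for that mean. We deduce the last assertion of (a). The mean of $g_\theta$ over a period is at most $C\sqrt\theta$. We fix $\theta<1/4$ so small that $\int G\le\sigma/2$ for all $\mu\le1$. Now (a) holds, and on $J$ the function $|\tilde e'|=|e'|+G$ lies between positive constants independent of $\ell$.

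\smallskip
\emph{2. Making the stress small.} Apply Proposition \ref{waves} with
$$
Q=\chi_3\Big(R-\lambda_{\min}(R)\Id+\frac2d(e-\EE-3\sigma)\Id\Big)\ge0 .
$$
Here $\frac12\int\tr Q=\chi_3(e-3\sigma-E[v])$, and $R-Q$ equals $(1-\chi_3)R$ up to a multiple of $\Id$. So the new generalized energy is arbitrarily close to $(1-\chi_3)\EE+\chi_3(e-3\sigma)$. Next apply Proposition \ref{axis} to $I_2\subset J$, and remove the trace of the stress. For any $\eta>0$ we obtain a subsolution $(v_1,R_1)$ with $v_1=0$ near $I_2\times\Gamma$ and
\begin{gather*}
\|v_1-v\|_{H^{-1}}\le\varepsilon/2,\qquad\EE_1\le e-2\sigma\qquad\text{for }t\ge t_0/2,\\
\|R_1\|\le\eta,\qquad E[v_1]\ge e-\tfrac72\sigma\qquad\text{for }t\in I_2 .
\end{gather*}

\smallskip
\emph{3. Confining the stress to short time intervals.} Concentration of the stress in time comes from \cite{BCV,CL}. We use a second-order form of the temporal corrector of \cite{CL}.

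Let $m$ be smooth and $1$-periodic, with mean $1$, with $0\le m\le2/\theta$, and with $m(s)=0$ for $|s|_{\mathbb Z}\ge\theta/2$. Let $m_1,m_2$ be periodic, with $m_1'=1-m$ and $m_2'=m_1$. Set
\begin{gather*}
Q_1=\chi_2R_1,\qquad z=\PP\dv Q_1,\qquad Q_2=\partial_tQ_1+v_1\otimes z+z\otimes v_1,\\
Z=\mu\,m_1(t/\mu)Q_1-\mu^2m_2(t/\mu)Q_2,\qquad w=\PP\dv Z .
\end{gather*}
We obtain a subsolution by setting
$$
v_2=v_1+w,\qquad R_2=R_1-\partial_tZ-v_1\otimes w-w\otimes v_1-w\otimes w .
$$
The fields $w$ and $\nabla w$ are uniformly $O(\mu)$. By the choice of $Q_2$, the terms of order $\mu$ in $R_2$ cancel, so that
$$
R_2=R_1-(1-m(t/\mu))Q_1+O(\mu^2)
$$
uniformly. Thus $\EE_2\le\EE_1+C\eta/\theta+O(\mu)$, where $C$ depends only on $d$. We fix $\eta$ with $C\eta/\theta\le\sigma/4$. For small $\ell$ we then have
\begin{equation}\label{room}
\EE_2\le\tilde e-\sigma\qquad\text{for }t\ge t_0/2 .
\end{equation}
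On the set $\Omega=\{t\in I_1:|t/\mu|_{\mathbb Z}\ge\theta/2\}$ we have
\begin{equation}\label{quiet}
R_2=O(\ell^3),\qquad\frac d{dt}E[v_2]=\int_{\T}R_2:\nabla v_2=O(\ell^3).
\end{equation}

\smallskip
\emph{4. Storing the spare energy in the vortex.} On $I_2$ define
$$
\beta_0=(\tilde e-E[v_2])^{1/2},\qquad\gamma=(1+2\delta)\frac{\ell^2|\tilde e'|}{2L\beta_0},\qquad\beta=(\beta_0^2-\gamma)^{1/2}.
$$
We have $\sigma\le\beta_0^2\le\frac72\sigma+o(1)$ and $\gamma=O(\ell^2)$. So $\beta^2\ge\sigma/2$ for small $\ell$. On $\Omega$, (\ref{quiet}) and the bound $\tilde e''=O(1/\mu)$ give $\gamma'=O(\ell^2/\mu)=o(1)$. Therefore
\begin{equation}\label{beta}
\beta'=-\frac{|\tilde e'|}{2\beta_0}+o(1)<0\qquad\text{on }\Omega .
\end{equation}
Let $\varphi$ be smooth and $1$-periodic with values in $[0,1]$, equal to $0$ for $|s|_{\mathbb Z}\le\theta/2$ and to $1$ for $|s|_{\mathbb Z}\ge\theta$. Set
$$
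\psi(t)=1-\chi_1(t)\varphi(t/\mu),\qquad\zeta=1-\psi^6,\qquad\alpha=\zeta\beta .
$$
The amplitude $\alpha$ is smooth and supported in $\Omega$. By (\ref{scaled}), the pair
$$
\tilde v=v_2+\alpha V_\ell,\qquad\tilde R=R_2-\alpha'\Sigma_\ell-\alpha(v_2\otimes V_\ell+V_\ell\otimes v_2)
$$
is a subsolution. For $t\in I_2$ and small $\ell$, we have $v_2=w$ on the support of $V_\ell$. Hence
\begin{equation}\label{cross}
\|v_2\otimes V_\ell\|_{L^1}=O(\mu\ell)=o(\ell^2),\qquad E[\tilde v]=E[v_2]+\alpha^2+o(\ell^2).
\end{equation}

\smallskip
\emph{5. The new triple is strict.} Outside $\Omega$ this follows from (\ref{room}), since nothing has changed before $t_0/2$. On $\Omega$, the inequality $1-\zeta^2\ge\psi^6$ gives
$$
E[v_2]+\alpha^2=\tilde e-\gamma-(1-\zeta^2)\beta^2\le\tilde e-\gamma-\frac\sigma2\psi^6 .
$$
By (\ref{beta}), $-\alpha'=\zeta|\beta'|-\zeta'\beta$, and $|\zeta'|\le C\psi^5/\mu$. So (\ref{scaled}), (\ref{quiet}) and (\ref{cross}) yield
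$$
\int_{\T}N(\tilde R)\le(1+\delta)\frac{\ell^2|\tilde e'|}{2L\beta_0}+C\ell^{1/2}\psi^5+o(\ell^2),
$$
with $C$ independent of $\ell$. By Young's inequality, $C\ell^{1/2}\psi^5\le\frac\sigma2\psi^6+O(\ell^3)$. Adding these estimates, we find on $\Omega$
$$
\tilde\EE\le\tilde e-\delta\,\frac{\ell^2|\tilde e'|}{2L\beta_0}+o(\ell^2).
$$
This gives a positive margin when $\ell$ is small.

\smallskip
\emph{6. Properties (b) and (c).} We have $\|\tilde v-v_1\|_{H^{-1}}=O(\ell)$, and $\tilde e-E[\tilde v]\le\beta_0^2+o(1)\le4\sigma$ on $I$. This proves (b).

Let $\tilde L=\beta_0L\ell^{-2}+\|\nabla v_2\|_{L^\infty}=\beta_0L\ell^{-2}+O(1)$. Then $S(\tilde v)\ge-\tilde L\,\Id$, and $\tilde L\to\infty$ uniformly on $I$. Since $V_\ell$ is steady,
$$
\|\PP\dv(\tilde v\otimes\tilde v)\|\le\|v_2\cdot\nabla v_2\|+\alpha\|w\cdot\nabla V_\ell+V_\ell\cdot\nabla w\|=O(1+\mu/\ell)=O(1).
$$
Finally, let $t\in I$ with $G(t)<1$. Then $|t/\mu|_{\mathbb Z}>\theta$, so $\zeta(t)=1$. By (\ref{cross}), $\tilde e-E[\tilde v]=\gamma+o(\ell^2)$ at that time, and therefore
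$$
2\tilde L\,(\tilde e-E[\tilde v])=(1+2\delta)|\tilde e'|+o(1).
$$
Since $2\delta<\varepsilon$, property (c) holds for small $\ell$. Proposition \ref{step} is proved.

\subsection{Passage to the limit}
Start from the triple $(v_0,R_0,e_0)$, with $e_0=e$, given by Proposition \ref{smooth}. For $q\ge1$, apply Proposition \ref{step} to $(v_{q-1},R_{q-1},e_{q-1})$, with the interval $I_q=[2^{-q},2^q]$ and a tolerance $\varepsilon_q$. Denote the result by $v_q,R_q,e_q,G_q,L_q$, and let
$$
K_q=\big(1+\sup_{I_q}L_q\big)\big(1+\sup_{I_q}\|v_q\|_{H^1}\big).
$$
We choose $\varepsilon_q\le\varepsilon\,8^{-q-1}$, and also $\varepsilon_q\le2^{-q}/K_j$ for $1\le j<q$.

The $v_q$ are bounded in $L^2$ and converge in $H^{-1}$, uniformly in time. Their limit $u$ is weakly continuous, starts from $a$, and satisfies (i). Moreover $E[u]\le\lim_je_j\le e_q$ and $\|u-v_q\|_{H^{-1}}\le2^{-q}/K_q$. On $I_q$ we get
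\begin{equation}\label{strong}
\begin{aligned}
\|u-v_q\|^2&=2E[u]-2E[v_q]-2\langle u-v_q,v_q\rangle\\
&\le2(e_q-E[v_q])+\frac{2^{1-q}}{1+L_q}.
\end{aligned}
\end{equation}
By (b), $v_q\to u$ in $L^2$, locally uniformly on $(0,\infty)$, and $\int N(R_q)\le e_q-E[v_q]\le\varepsilon_q$ on $I_q$. Thus $u$ solves (\ref{euler}) for $t>0$. By weak continuity it is a weak solution from $a$. Its energy is $e(t)-\int_0^tG$, where $G=\sum_qG_q$. Since $G_q$ vanishes before $2^{-q-1}$, we have $\int_0^tG\le\varepsilon\min(1,t^2)$.

Fix $\tau>0$ and consider the means of $G$ on intervals that contain $\tau$ and shrink to it. If $G(\tau)=\infty$, they tend to $\infty$ by Fatou's lemma. If $G(\tau)<\infty$, they tend to $G(\tau)$ by dominated convergence in the sum over $q$, because (a) applies at $\tau$ for all large $q$. This proves (ii). (Functions with a derivative everywhere, infinite on a given null set, go back to \cite{Za}.)

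It remains to prove (iii). The solution $u(\tau+\cdot)$ competes in (\ref{rate}), so $r^*(u(\tau))\le e'(\tau)-G(\tau)$. If $G(\tau)=\infty$, this is an equality. Otherwise $G_q(\tau)<1$ for all large $q$. Then (c) and (\ref{strong}) give
$$
L_q(\tau)\|u(\tau)-v_q(\tau)\|^2\le(1+\varepsilon_q)|e_q'(\tau)|+2^{1-q}\longrightarrow|e'(\tau)|+G(\tau).
$$
By (c) again, Theorem \ref{dual} applies to the fields $v_q(\tau)$ and the numbers $L_q(\tau)$. It gives $r^*(u(\tau))\ge e'(\tau)-G(\tau)$. The proof of Theorem \ref{approx} is complete.

\section{Proof of Theorem \ref{main}}\label{s4}

Part (i) is contained in Proposition \ref{branch}. Assume $\tau^*<\infty$, let $a=u^*(\tau^*)$, and take $\tau^*$ as the origin of time. Let $g$ be a deficit of $a$, and let $\kappa\in[0,\infty]$ satisfy $\liminf_{t\downarrow0}g(t)/t\ge\kappa$. We construct infinitely many solutions as in (ii) whose energy has right derivative $-\kappa$ at the origin.

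Replace $g$ by $\min(g,t^2)$, $\min(g,\kappa t)$ or $\min(g,\sqrt t)$, according to whether $\kappa$ is zero, finite and positive, or infinite. Then $g(0+)=0$ and $g(t)/t\to\kappa$. For $n\ge1$, let
$$
y_n=\sum_{j\ge1}2^{-j}g\Big(\frac1{n+j}\Big).
$$
We have $y_n<g(\frac1{n+1})$ and $2y_n=g(\frac1{n+1})+y_{n+1}$, so $y_{n+1}<y_n$. Also $y_n\to0$. Finally $ny_n\to\kappa$, by dominated convergence if $\kappa<\infty$ and by Fatou's lemma otherwise. Choose a smooth $f$ on $(0,\infty)$ with $f'>0$ and $f(1/n)=y_n$, and with $f(\infty)$ equal to any given number in $(y_1,g(1))$. Then $f(t)/t\to\kappa$ as $t\downarrow0$, and $\inf_{t\ge s}(g-f)>0$ for every $s>0$.

Theorem \ref{approx} therefore applies with $e=E[a]-f$. The resulting solution has an absolutely continuous, strictly decreasing energy on $[0,\infty)$, with right derivative $-\kappa$ at $0$. Its energy at infinity is within $\varepsilon$ of $E[a]-f(\infty)$. Varying $f(\infty)$ and $\varepsilon$ gives infinitely many solutions, and we attach them to $u^*$.

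The value $\kappa=0$ is always allowed, since $a$ is branching. This proves (ii), shows that $r^*(a)\le0$, and proves (iii) when $r^*(a)=0$. If $r^*(a)$ is negative and attained, Proposition \ref{branch}(i) allows $\kappa=-r^*(a)$. If $r^*(a)=-\infty$, the same proposition gives deficits $g_n$ with $\liminf g_n(t)/t\ge2^n$. By convexity, $\sum_{n\ge1}2^{-n}g_n$ is a deficit, and it allows $\kappa=\infty$. This proves (iii).

For (iv), take $b\in\HH$ and $\eta>0$. Apply Theorem \ref{approx} to a relaxed solution from $b$ with energy at most $E[b]$, and to $e(t)=E[b]+\eta+\eta/(1+t)$. As $s\downarrow0$, $u(s)$ tends weakly to $b$, so $\limsup\|u(s)-b\|^2\le4\eta$. For every $s>0$, the rate $r^*(u(s))$ is negative and attained. By Proposition \ref{branch}, $u(s)$ is a branching state, and so $\tau^*=0$ for this datum. The theorem is proved.

\section{Appendix 1: Proofs of Propositions \ref{branch} and \ref{smooth}}

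Restarting a relaxed solution, taking convex combinations and mollifying at a time-dependent scale are the devices of \cite[Lemma 3]{DW}. The link between loss of energy and non-uniqueness is also pointed out in that paper.

\subsubsection*{Proof of Proposition \ref{branch}}
For (i), choose $T,c>0$ with $E[v(t)]\le E[a]-ct$ on $[0,T]$, and restart $v$ at $T$. A deficit is given by
$$
g(t)=\inf\{E[a]-E[v(s)]:\min(t,T)\le s\le T\}.
$$
For each $\kappa'\in(0,\kappa)$ there is $T'\in(0,T]$ with $E[a]-E[v(s)]\ge\kappa's$ on $[0,T']$. Hence $g(t)\ge\min(\kappa't,cT')$ for $t\le T$, which proves (i).

For (ii), let $a$ be a state that is not branching. Let $\mathcal S$ be the nonempty convex set of relaxed solutions from $a$ with energy at most $E[a]$. We claim that there is $\delta>0$ such that
\begin{equation}\label{rigid}
E[v(t)]=E[a]\qquad\text{for all }(v,M)\in\mathcal S,\quad0\le t<\delta .
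\end{equation}
The inequality $\le$ holds at all times, by weak continuity. If the claim fails, there are $t_n\to0$ and elements of $\mathcal S$ with $c_n=E[a]-E[v_n(t_n)]>0$. Restart the $n$-th element at $t_n$, and combine them with weights $2^{-n}$. This gives the deficit $\sum_n2^{-n}c_n1_{t>t_n}$, a contradiction.

By (\ref{rigid}), $M=v\otimes v$ on $(0,\delta)$. By the strict convexity of $E$, all elements of $\mathcal S$ agree on $[0,\delta)$. They define there a weak solution of constant energy. None of its states is branching, since a concatenation would contradict (\ref{rigid}). Every admissible solution from $a$, restarted if necessary, belongs to $\mathcal S$ and so agrees with this one for a short time. By (i), $r^*(a)\ge0$, so the criterion holds at the initial time.

Now let $\tau^*$ be the supremum of the $T$ for which some admissible solution from $u_0$ on $[0,T)$ has no branching state, with $\tau^*=0$ if there is none. Any other admissible solution agrees with such a solution where both are defined. Indeed, the maximal initial interval of agreement is closed by weak continuity, and the previous paragraph extends it. This defines $u^*$ on $[0,\tau^*)$.

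If $0<\tau^*<\infty$, then $u^*$ is bounded in $L^2$ and Lipschitz with values in $H^{-k}$ for large $k$. It therefore has a weak limit $u^*(\tau^*)$, and it remains admissible by lower semicontinuity. If $\tau^*=0$, we set $u^*(0)=u_0$. In both cases $u^*(\tau^*)$ is branching, since otherwise we could continue beyond $\tau^*$.

\subsubsection*{Proof of Proposition \ref{smooth}}
Let $m(s)$ be the positive nondecreasing function on the left of (\ref{margin}). Choose $\rho$ smooth on $(0,\infty)$, with $\rho(0+)=0$, with $\sup\rho$ small, and with
$$
0<\rho'\le1,\qquad\rho'\,(1+\sup e)\le m/2 .
$$
Let $\phi(s,z)$ be a smooth probability density, compactly supported in $(0,1)\times\{|z|<1\}$ and even in $z$. Let a bar denote integration against $\phi(s,z)\,ds\,dz$, with $v$ and $M$ evaluated at $(t+\rho(t)s,\,x+\rho(t)z)$. Set
$$
v_0=\overline{v},\qquad M_0=\overline{(1+\rho's)M-\rho'(z\otimes v+v\otimes z)+\rho'^2z\otimes z}.
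$$
These fields are smooth for $t>0$. Since $\dv(z\otimes v+v\otimes z)=z\cdot\nabla v$, the chain rule gives $\partial_tv_0+\PP\dv M_0=0$. By Jensen's inequality,
$$
M_0\ge\overline{(v-\rho'z)\otimes(v-\rho'z)}\ge v_0\otimes v_0 .
$$
So $R_0=M_0-v_0\otimes v_0\ge0$ defines a subsolution. The term in $z\cdot v$ has zero integral because $\phi$ is even in $z$. As $e$ is decreasing, we obtain
$$
\EE_0\le\frac12\int_{\T}\tr M_0\le(1+\rho')(e-m)+\frac{\rho'^2}2\le e-\frac m2 .
$$
Hence $(v_0,R_0,e)$ is a strict triple. Finally, $v$ is bounded in $L^2$ and Lipschitz with values in some $H^{-k}$, so it is uniformly continuous with values in $H^{-1}$. The two remaining assertions follow from the smallness of $\sup\rho$ and from $\rho(0+)=0$.

\end{document}
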